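\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Dynamical comparison in arbitrary dimension]{Dynamical comparison for local homeomorphisms in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove dynamical comparison for the Deaconu--Renault groupoid of every minimal surjective local homeomorphism of a compact Hausdorff space. This removes the dimension assumption from a theorem of Geffen--Hua--Kranz. The result extends to actions of commutative or finitely generated Ore monoids in amenable groups, and to all minimal actions of countable amenable groups on compact Hausdorff spaces. As corollaries, we obtain Kirchberg algebras from non-injective local homeomorphisms in any dimension, and almost finiteness of free minimal actions of amenable groups with the small boundary property. Surjectivity can be omitted in finite dimension, where we prove comparison for all minimal amenable \'etale groupoids. A counterexample shows that it cannot be omitted in general.
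\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\emph{Dynamical comparison} was formulated by Kerr \cite{Kerr} for group actions and by Ma \cite{Ma} for \'etale groupoids. It asks that invariant measures be the only obstruction to cutting a closed set into pieces and moving these disjointly into an open set. Its consequences depend on whether such measures exist. In the \emph{stably finite} regime, comparison and the small boundary property together characterize almost finiteness of free actions of amenable groups \cite{KS}. In the \emph{purely infinite} regime, comparison compresses the whole space into every nonempty open set and leads to Kirchberg algebras \cite{Ma}.

For amenable systems on zero-dimensional spaces, the problem has recently been solved. Glasner--Liu \cite{GL} proved comparison for all actions of countable amenable groups on such spaces, and deduced it for free actions on finite-dimensional spaces. Their method was extended to minimal amenable ample groupoids by Elek--Tim\'ar \cite{ET} in the principal case and by Liu--Ma--Wu \cite{LMW} in general. Comparison can fail without amenability \cite{BP}. Much less is known in infinite dimension. The positive results there rely on special features of the acting group, such as polynomial growth \cite{Nar} or paradoxical towers \cite{GGKN}, and Keuppens--Mart\'inez \cite{KM} have found a minimal amenable groupoid without comparison.

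Geffen--Hua--Kranz \cite[Theorem~A]{GHK} established comparison for minimal surjective local homeomorphisms of finite-dimensional compact metrizable spaces, and asked whether the dimension assumption is needed. We show that it is not, and that the single map can be replaced by a semigroup. By an \emph{Ore monoid} in a group $\Gamma$ we mean a submonoid $P$ with $P^{-1}P=PP^{-1}=\Gamma$.

\begin{alphthm}[Theorems \ref{thm-noninjective} and \ref{thm-group}]\label{thmA}
Let $P$ be an Ore monoid in a countable amenable group. Assume that $P$ is commutative, or that it is generated by its invertible elements and finitely many others. Let $T$ be a minimal action of $P$ by surjective local homeomorphisms of a compact Hausdorff space. Then the Deaconu--Renault groupoid $G_T$ satisfies dynamical comparison. In particular, dynamical comparison holds for
\begin{enumerate}
\item every minimal surjective local homeomorphism of a compact Hausdorff space, and every minimal action of $\N^k$ by surjective local homeomorphisms of such a space;
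\item every minimal action of a countable amenable group on a compact Hausdorff space.
\end{enumerate}
\end{alphthm}

Part (ii) answers \cite[Problem~XXXIII]{STW} for amenable groups, with no freeness assumption. Part (i) removes finite dimensionality from the theorem of Carlsen--Thomsen \cite{CT} on local homeomorphisms:

\begin{alphcor}
Let $T$ be a minimal surjective non-injective local homeomorphism of a compact metrizable space. Then $C^*_r(G_T)$ is a UCT Kirchberg algebra. The same holds for minimal actions of $\N^k$ by surjective local homeomorphisms of such a space, not all injective, provided that $G_T$ is topologically principal.
\end{alphcor}
\begin{proof}
For a single map, $G_T$ is topologically principal. Otherwise, Baire's theorem gives a nonempty open set of periodic points. Every orbit of $G_T$ meets this set infinitely often, although it contains at most one cycle. In both cases $G_T$ is amenable \cite[Lemma~3.5]{SW}, so $C^*_r(G_T)$ is nuclear and satisfies the UCT \cite{ADR,Tu}. By Theorem~\ref{thm-noninjective}, $G_T$ has comparison and no invariant probability measure. For minimal topologically principal groupoids, this makes $C^*_r(G_T)$ simple and purely infinite \cite[Corollary~1.2]{Ma}.
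\end{proof}

In the stably finite regime, Theorem~\ref{thmA} combines with \cite[Theorem~6.1]{KS} and \cite[Theorem~12.4]{Kerr} to give the next statement. It was proved in \cite{GL} under the stronger topological small boundary property.

\begin{alphcor}
A free minimal action of a countably infinite amenable group on a compact metrizable space is almost finite if and only if it has the small boundary property. In this case its crossed product is $\mathcal Z$-stable.
\end{alphcor}

In finite dimension, our method needs no semigroup structure. It extends the comparison theorems of \cite{ET,LMW} beyond dimension zero.

\begin{alphthm}[Theorem \ref{thm-thin}]\label{thmD}
Every minimal amenable second countable Hausdorff \'etale groupoid with a compact unit space of finite covering dimension satisfies dynamical comparison.
\end{alphthm}

Thus the theorem of \cite{GHK} remains true if either finite dimensionality or surjectivity is dropped. It becomes false if both are dropped.

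\begin{alphthm}[Theorems \ref{thm-nomeasure} and \ref{thm-example}]\label{thmE}
There is a minimal local homeomorphism $T$ of a compact metrizable space such that $G_T$ is principal and fails dynamical comparison. On the other hand, every minimal local homeomorphism of a compact Hausdorff space whose groupoid has no invariant probability measure satisfies dynamical comparison.
\end{alphthm}

Unlike the example in \cite{KM}, ours has invariant measures. It is equivalent to the groupoid of a minimal homeomorphism, so comparison is not preserved by equivalence of groupoids.

The proof of Theorem~\ref{thmA} treats the two regimes separately. For non-injective maps, we transport copies of an open set forward in packets of a fixed size. Copies are lost only where two packets merge, and the merger pays for the loss. The estimate is therefore uniform in the number of iterations, whatever the dimension.

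For group actions, the thin boundaries of \cite{GHK} are unavailable, since the mean dimension may be positive. Instead, we move both sets to be compared into a very small open set $V$, where two continuous functions encode them. In the factor generated by these functions, any finite number of suitably chosen boundaries fits into two copies of $V$. This suffices to prove a version of the three-to-two theorem of Glasner--Liu with a controlled error, and the errors stay bounded under iteration. We do not know whether part (ii) extends to all minimal amenable actions of nonamenable groups in infinite dimension, as conjectured in \cite{GGKN}.

\section{Dynamical comparison and boundary bounds}\label{sec-prelim}
This section extends subequivalence from sets to functions, and states the technical theorem behind our results on group actions and finite-dimensional spaces.

Throughout, $G$ is a locally compact Hausdorff \'etale groupoid with compact unit space $X$. An open bisection $B$ induces a homeomorphism $\theta_B\colon s(B)\to r(B)$. We write $M(G)$ for the compact, possibly empty, set of invariant Radon probability measures on $X$, and $\mu(f)=\int f\,d\mu$. Functions called \emph{usc} or \emph{lsc} are bounded, take values in $\N=\{0,1,\dots\}$, and are upper or lower semicontinuous, respectively.

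\begin{defi}[Dynamical comparison]
For $f$ usc and $g$ lsc, write $f\prec g$ if there are open bisections $B_1,\dots,B_n$ with
\[f\le\sum_i1_{s(B_i)}\qquad\text{and}\qquad\sum_i1_{r(B_i)}\le g.\]
For $h$ and $g$ lsc, write $h\precsim g$ if $f\prec g$ for all usc $f\le h$. For $A$ closed and $U$ open, $A\prec U$ means $1_A\prec1_U$. A minimal groupoid satisfies \emph{dynamical comparison} if $A\prec U$ whenever $U\ne\emptyset$ and $\mu(A)<\mu(U)$ for all $\mu\in M(G)$.
\end{defi}

This is the notion of comparison used in \cite{GHK}. We will often use two consequences of compactness.
\begin{itemize}
\item \emph{Shrinking.} If $f$ is usc and $f\le\sum_j1_{O_j}$ for finitely many open sets $O_j$, then also $f\le\sum_j1_{O_j'}$ for some open $O_j'$ with $\overline{O_j'}\subset O_j$.
\item \emph{Fattening.} If $f_1+\dots+f_n\le g$ with $f_i$ usc and $g$ lsc, then there are lsc $g_i\ge f_i$ with $g_1+\dots+g_n\le g$.
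\end{itemize}
Indeed, as the $O_j'$ grow, or as closed neighbourhoods of the sets $\{f_i\ge l\}$ decrease, the sets where the inequality fails form a directed family of closed sets with empty intersection. Also, Urysohn's lemma provides a continuous function between any usc $f$ and any lsc $g\ge f$.

The next two lemmas belong to the theory of type semigroups \cite{Ma,KMP}. We include short proofs.

\begin{lemma}\label{lem-refine}
Suppose that $\sum_{i=1}^nf_i\le\sum_{j=1}^m1_{O_j}$, with $f_i$ usc and $O_j$ open. Then there are open sets $W_{ij}\subset O_j$, pairwise disjoint for each fixed $j$, such that $f_i\le\sum_j1_{W_{ij}}$ for all $i$.
\end{lemma}
\begin{proof}
Shrinking and fattening give continuous $a_i\ge f_i$ and $0\le b_j\le1_{O_j}$ with $\sum a_i\le\sum b_j$. Put $\tau_j=b_1+\dots+b_{j-1}+b_j/(j+1)$ and
\[W_{ij}=\{b_j>0\}\cap\{a_1+\dots+a_{i-1}<\tau_j<a_1+\dots+a_i\}.\]
For each $x$, the numbers $\tau_j(x)$ with $b_j(x)>0$ cut $[0,\sum b_j(x)]$ into intervals of length less than $1$, because $1/(j+1)$ is strictly decreasing. An open subinterval of length $a_i(x)$ therefore contains at least $f_i(x)$ of them.
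\end{proof}

Let $G_n$ be the product of $G$ with the pair groupoid on $\{1,\dots,n\}$. For a function $f$ on its unit space, put $\sigma f(x)=\sum_if(x,i)$.

\begin{lemma}\label{lem-basic}
Let $f$ be usc and let $g,h$ be lsc.
\begin{enumerate}
\item If $f\le g$, then $f\prec g$. If $f\prec g$, then $f\le f'\precsim g$ for some lsc $f'$.
\item Both relations are compatible with addition, and $f\prec h\precsim g$ implies $f\prec g$. Moreover, $h\precsim g$ implies $\mu(h)\le\mu(g)$ for all $\mu\in M(G)$.
\item For functions on the unit space of $G_n$, we have $f\prec g$ if and only if $\sigma f\prec\sigma g$ in $G$.
\item Let $G$ be minimal. If $g\ne0$, then $1\precsim ng$ for some $n$. If $X$ is infinite, $U\ne\emptyset$ is open and $n\ge1$, then every nonempty open set contains a nonempty open set $V$ with $n1_V\precsim1_U$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), use the bisections $\{g\ge l\}\subset X$, and take $f'=\sum1_{s(B_i)}$. In (ii), additivity follows by shrinking, and the last claim by regularity. For transitivity, let $B_i$ witness $f\prec h$. Choose compact $K_i\subset r(B_i)$ with $f\le\sum1_{\theta_{B_i}^{-1}(K_i)}$, and let $C_j$ witness $\sum1_{K_i}\prec g$. Apply Lemma~\ref{lem-refine} to $\sum1_{K_i}\le\sum1_{s(C_j)}$. The bisections $C_jW_{ij}B_i$ witness $f\prec g$.

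For (iii), identify $X$ with $X\times\{1\}$. Moving between sheets gives $h\precsim\sigma h\precsim h$ for lsc $h$. The claim follows from (i), (ii) and fattening. The first part of (iv) follows from compactness. For the second, $X$ has no isolated points, so every orbit meets $U$ in $n$ distinct points.
\end{proof}

Following \cite{GHK}, a closed set is \emph{thin} if it is $\prec U$ for every nonempty open $U$, and $G$ has the \emph{thin boundary property} if $X$ has a basis of open sets with thin boundaries. We work with a weaker, quantitative condition.

\begin{defi}[Boundary bounds]
An lsc function $e$ is a \emph{boundary bound} for $G$ if, for every finite family of inclusions $K_j\subset O_j$ of closed sets in open sets, there are open sets $R_j$ with
\[K_j\subset R_j\subset\overline{R_j}\subset O_j\qquad\text{and}\qquad\sum_j1_{\partial R_j}\prec e.\]
\end{defi}

\begin{theorem}\label{thm-bound}
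Let $G$ be minimal, amenable and second countable, and let $e\ne0$ be a boundary bound. If $f$ is usc, $g\ne0$ is lsc, and $\mu(f)<\mu(g)$ for all $\mu\in M(G)$, then $f\prec g+14e$.
\end{theorem}

The proof is given in Section~\ref{sec-orient}. The theorem is used only in Section~\ref{sec-factor}, so the results on non-injective maps do not depend on it.

\section{Transport along local homeomorphisms}\label{sec-transport}
In this section we prove Theorem~\ref{thmA} for actions containing a non-injective map. Amenability is not needed here.

Let $P$ be an Ore monoid in a countable group $\Gamma$. Finitely many elements of $P$ have a common left multiple and a common right multiple, and finitely many elements of $\Gamma$ can be written as $a^{-1}b_i$ with $a,b_i\in P$. An action $T$ of $P$ by local homeomorphisms of $X$ has the \emph{Deaconu--Renault groupoid}
\[G_T=\{(x,p^{-1}q,y)\mid p,q\in P,\ T_px=T_qy\},\]
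with range $x$ and source $y$; see \cite{ER}. A basis of its topology is obtained by fixing $p,q$ and restricting $x,y$ to open sets. The action is \emph{minimal} if $G_T$ is. The \emph{transfer operators}
\[L_pf(x)=\sum_{T_py=x}f(y)\]
satisfy $L_{pq}=L_pL_q$. They preserve continuity and semicontinuity, since each $T_p$ is a finite covering of its clopen image. If $g$ is lsc and vanishes outside an open set on which $T_p$ is injective, then $L_pg\precsim g$.

The key lemma replaces this last inequality by one that holds for all $g$ and can be iterated. For an integer $m$, put
\[\Phi(g)=m\,(g+1_{\{g>0\}}).\]
One may picture a pile of $g(x)$ packets of size $m$ at $x$, with one spare packet for each nonempty pile.

\begin{lemma}\label{lem-transport}
Suppose that $X$ is covered by fewer than $m$ open sets on which $T_p$ is injective. Then $\Phi(L_pg)\precsim\Phi(g)$ for every lsc function $g$.
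\end{lemma}
\begin{proof}
Write $L=L_p$, and let $f\le\Phi(Lg)$ be usc. Since fibers are finite, shrinking the sets $\{g\ge l\}$ gives a usc $g'\le g$ with $f\le\Phi(Lg')$. Choose a continuous $u$ with $\Phi(g')\le u\le\Phi(g)$. Let $O_1,\dots,O_k$ be the given cover, with a subordinate partition of unity $\chi_1,\dots,\chi_k$. Put
\[\chi_0=\min\{1,(2u-(Lu)\circ T_p)_+\},\qquad O_0=\{\chi_0>0\}.\]
A point of $O_0$ carries more than half of the $u$-mass of its fiber, so $T_p$ is injective on $O_0$. Define
\[u_0=\chi_0u,\qquad u_i=(1-\chi_0)\chi_iu\quad(1\le i\le k),\qquad h=\sum_{i=0}^kL\lfloor u_i\rfloor.\]
As $\sum\lfloor u_i\rfloor\le\Phi(g)$, there are lsc $g_i\ge\lfloor u_i\rfloor$, vanishing outside $O_i$, with $\sum g_i\le\Phi(g)$. Hence $h\le\sum Lg_i\precsim\Phi(g)$, and it remains to show that $\Phi(Lg')\le h$.

Each fiber meets each $O_i$ at most once, so $h\ge Lu-m$. Fix $x$ with $Lg'(x)>0$. If $g'$ is positive at two or more points of $T_p^{-1}(x)$, then $Lu(x)\ge m(Lg'(x)+2)$, and we are done. Otherwise $g'$ is positive at a unique point $y$ of the fiber, and $u(y)\ge\Phi(Lg')(x)\ge2m$. If $Lu(x)-u(y)\ge m$, then $h(x)\ge u(y)$. If not, then $2u(y)-Lu(x)>m$, so $\chi_0(y)=1$ and $h(x)\ge\lfloor u(y)\rfloor$. In both cases $h(x)\ge\Phi(Lg')(x)$.
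\end{proof}

Next we pass to large fibers. For $P=\N$, part (ii) below is \cite[Lemma~3.2]{GHK}.

\begin{lemma}\label{lem-fibers}
Let $T$ be a minimal action of $P$ by surjective local homeomorphisms.
\begin{enumerate}
\item For every nonempty open $V$, there is a finite $F\subset P$ with $X=\bigcup_{d\in F}T_d(V)$.
\item If some $T_t$ is not injective, then $L_p1\ge2$ for some $p\in P$.
\end{enumerate}
\end{lemma}
\begin{proof}
By minimality, finitely many sets $T_{p_i}^{-1}(T_{q_i}V)$ cover $X$. Choose a common left multiple $p=a_ip_i$. Applying the surjection $T_p$ gives $X=\bigcup_iT_{a_iq_i}(V)$.

For (ii), apply (i) to $V=\{L_t1\ge2\}$ and choose $p\in\bigcap_{d\in F}dtP$. Since $L_c1\ge1$ for all $c\in P$, we have $L_p1\ge L_dL_t1\ge2$ on $T_d(V)$ for every $d\in F$.
\end{proof}

\begin{theorem}\label{thm-noninjective}
Assume that $P$ is commutative, or generated by its invertible elements and finitely many others. Let $T$ be a minimal action of $P$ by surjective local homeomorphisms of a compact Hausdorff space $X$, not all injective. Then $X\prec U$ for every nonempty open $U$. In particular, $G_T$ satisfies dynamical comparison and $M(G_T)=\emptyset$.
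\end{theorem}
\begin{proof}
Note that $X$ is infinite. Fix $p$ with $L_p1\ge2$, and choose $m$ such that Lemma~\ref{lem-transport} applies to $p$. If $P$ is not commutative, choose $m$ so that the lemma applies to all generators. By iteration,
\begin{equation}\label{eq-iterate}
\Phi(L_bg)\precsim\Phi(g)
\end{equation}
for all powers $b$ of $p$, and for all $b\in P$ in the noncommutative case.

Choose a nonempty open $V$ with $2m1_V\precsim1_U$, and a finite $F\subset P$ with $\sum_{d\in F}L_d1_V\ge1$. If $P$ is commutative, choose $c$ such that, for each $d\in F$, the space $X$ is covered by $c$ open sets on which $T_d$ is injective. Otherwise put $c=2m$. Set $M=c|F|$ and $C=\|\sum_{d\in F}L_d1\|_\infty$. Choose $n$ with $2^n>MC$, and define
\[q=p^n,\qquad W=\{L_q1_V\ge M\}.\]
There are $a,b_d\in P$ with $aqd=b_dq$ for all $d\in F$. In the commutative case we take $a=1$ and $b_d=d$. By the choice of $c$, or by \eqref{eq-iterate}, we have $1_{T_{b_d}(W)}\precsim c1_W$.

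We claim that the sets $T_{b_d}(W)$ cover $X$. If $x$ lies in none of them, then $L_q1_V<M$ on every fiber $T_{b_d}^{-1}(x)$. Using $L_q1\ge2^n$, we obtain
\begin{align*}
L_{aq}1(x)&\le\sum_dL_{aqd}1_V(x)=\sum_dL_{b_d}L_q1_V(x)\le M\sum_dL_{b_d}1(x)\\
&\le M2^{-n}\sum_dL_{b_dq}1(x)=M2^{-n}L_{aq}\Big(\sum_dL_d1\Big)(x)\le MC2^{-n}L_{aq}1(x).
\end{align*}
This is impossible because $L_{aq}1(x)\ge1$. Therefore
\[1\le\sum_d1_{T_{b_d}(W)}\precsim M1_W\le\Phi(L_q1_V)\precsim\Phi(1_V)=2m1_V\precsim1_U.\]
Finally, an invariant probability measure would give full mass to each of two disjoint open sets.
\end{proof}

\section{Factors with small boundary bounds}\label{sec-factor}
Here we deduce Theorem~\ref{thmD} and the invertible case of Theorem~\ref{thmA} from Theorem~\ref{thm-bound}. For a minimal groupoid with finite unit space, comparison is a matter of counting, so we assume that $X$ is infinite. The first lemma sets aside room for the error term.

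\begin{lemma}\label{lem-room}
Let $G$ be minimal, let $A$ be closed, and let $U\ne\emptyset$ be open with $\mu(A)<\mu(U)$ for all $\mu\in M(G)$. Then there are nonempty open sets $U_1$ and $V$ such that $1_{U_1}+28\cdot1_V\precsim1_U$ and $\mu(A)+2\mu(V)<\mu(U_1)$ for all $\mu\in M(G)$.
\end{lemma}
\begin{proof}
By semicontinuity, there is $n$ with $\mu(U)-\mu(A)>3/n$ for all $\mu\in M(G)$. Use Lemma~\ref{lem-basic}(iv) to choose nonempty open sets $U',U_0,V$ with
\[\overline{U_0}\subsetneq U'\subset U,\qquad n1_{U'}\precsim1,\qquad28\cdot1_V\precsim1_{U_0}.\]
Then $\mu(V)\le\mu(\overline{U_0})\le1/n$, so $U_1=U\setminus\overline{U_0}$ works.
\end{proof}

\begin{theorem}\label{thm-thin}
Let $G$ be minimal, amenable and second countable. If $G$ has the thin boundary property, in particular if $\dim X<\infty$, then $G$ satisfies dynamical comparison.
\end{theorem}
\begin{proof}
By \cite[Theorem~D]{GHK}, every minimal second countable Hausdorff \'etale groupoid with a finite-dimensional compact unit space has the thin boundary property. Let $A,U,U_1,V$ be as in Lemma~\ref{lem-room}. As $V$ contains arbitrarily many disjoint nonempty open sets, any finite sum of indicator functions of thin sets is $\prec1_V$. So $1_V$ is a boundary bound, and Theorem~\ref{thm-bound} gives $1_A\prec1_{U_1}+14\cdot1_V\precsim1_U$.
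\end{proof}

For group actions, a small boundary bound can be found on a suitable factor. The point is that level sets of one function are disjoint, however many translates of the function are involved.

\begin{lemma}\label{lem-levels}
Let a group $\Gamma$ act on a compact Hausdorff space $Y$. Let $u,v\colon Y\to[0,\infty)$ be continuous functions whose translates separate points. Then $1_{\{u>0\}}+1_{\{v>0\}}$ is a boundary bound for $\Gamma\ltimes Y$.
\end{lemma}
\begin{proof}
A \emph{box} is a finite intersection of sets $\{\alpha<\psi\circ\gamma<\beta\}$ with $\psi\in\{u,v\}$ and $\gamma\in\Gamma$. Given $K_j\subset O_j$, cover each $K_j$ by finitely many boxes such that the corresponding closed boxes lie in $O_j$. After slightly enlarging the intervals, we may assume that all endpoints, over all boxes and all $j$, are distinct and nonzero. Let $R_j$ be the union of the boxes chosen for $K_j$.

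Then $\sum_j1_{\partial R_j}$ is at most a sum of indicator functions of sets $\gamma^{-1}\{\psi=\alpha\}$, one for each endpoint $\alpha$. For fixed $\psi$, the sets $\{\psi=\alpha\}$ are disjoint closed subsets of $\{\psi>0\}$. They have disjoint open neighbourhoods in $\{\psi>0\}$, which proves the claim.
\end{proof}

\begin{theorem}\label{thm-group}
Every minimal action of a countable amenable group $\Gamma$ on a compact Hausdorff space $X$ satisfies dynamical comparison.
\end{theorem}
\begin{proof}
Let $A,U,U_1,V$ be as in Lemma~\ref{lem-room}. We first move $A$ and $U_1$ into $V$, with a small loss of measure. Choose a continuous $b\colon X\to[0,1]$ which vanishes outside $V$ and equals $1$ on a nonempty open set. By minimality, there are $\gamma_1,\dots,\gamma_n$ such that the functions $b_i=b\circ\gamma_i$ satisfy $\max_ib_i=1$. Choose distinct $t_1,\dots,t_n\in(0,1)$ and put
\begin{align*}
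O_i&=\{b_i>t_i,\text{ and }b_j<t_j\text{ for all }j<i\},\\
K_i&=\{b_i\ge t_i,\text{ and }b_j\le t_j\text{ for all }j<i\}.
\end{align*}
Let $w=\sum_i1_{\{b_i=t_i\}}$. Considering the first $i$ with $b_i(x)>t_i$ shows that
\[1-w\le\sum_i1_{O_i}\le1\le\sum_i1_{K_i}\le1+w.\]
Every invariant probability measure satisfies $\mu(w)=\sum_i\mu(\{b=t_i\})\le\mu(V)$. Define
\[f=\sum_i1_{\gamma_i(A\cap K_i)},\qquad g=\sum_i1_{\gamma_i(U_1\cap O_i)}.\]
Then $f$ is usc, $g$ is lsc, and both vanish outside a compact subset of $V$. We have $g\precsim1_{U_1}$, and fattening shows that $1_A\prec h$ for every lsc $h\ge f$. Moreover,
\[\mu(f)\le\mu(A)+\mu(V)<\mu(U_1)-\mu(V)\le\mu(g).\]
By regularity and compactness of the set of invariant probability measures, there are continuous $u\ge f$ and $0\le v\le g$, vanishing outside $V$, with $\mu(u)<\mu(v)$ for all such measures.

Let $Y$ be the image of $X$ under $x\mapsto(u(\gamma x),v(\gamma x))_{\gamma\in\Gamma}$. It is a minimal metrizable factor of $X$, and we regard $u,v$ also as functions on $Y$. Since $\Gamma$ is amenable, $\Gamma\ltimes Y$ is amenable, and invariant probability measures on $Y$ exist and lift to $X$. Hence $\nu(\lfloor u\rfloor)<\nu(\lceil v\rceil)$ for all $\nu\in M(\Gamma\ltimes Y)$, and $v\ne0$. Lemma~\ref{lem-levels} and Theorem~\ref{thm-bound} yield
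\[\lfloor u\rfloor\prec\lceil v\rceil+14\,(1_{\{u>0\}}+1_{\{v>0\}})\]
in $\Gamma\ltimes Y$. Open bisections pull back to $\Gamma\ltimes X$, so $f\prec g+28\cdot1_V$ there. Choose an lsc $h$ with $f\le h\precsim g+28\cdot1_V$. Then $1_A\prec h\precsim1_{U_1}+28\cdot1_V\precsim1_U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If some $T_p$ is not injective, apply Theorem~\ref{thm-noninjective}. Otherwise $p^{-1}q\mapsto T_p^{-1}T_q$ is a minimal action of the ambient group with transformation groupoid $G_T$, and Theorem~\ref{thm-group} applies.
\end{proof}

\section{Local homeomorphisms without surjectivity}\label{sec-nonsurj}
This section proves Theorem~\ref{thmE}. We consider a single local homeomorphism $T\colon X\to X$ with transfer operator $L$. In the absence of invariant measures, $T$ turns out to be surjective on a clopen set that it eventually reaches.

\begin{theorem}\label{thm-nomeasure}
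Let $T$ be a minimal local homeomorphism of a compact Hausdorff space with $M(G_T)=\emptyset$. Then $G_T$ satisfies dynamical comparison.
\end{theorem}
\begin{proof}
A probability measure with $\mu(Lh)=\mu(h)$ for all $h\in C(X,\R)$ would be invariant. By the Hahn--Banach theorem, there is thus $h\in C(X,\R)$ with $Lh-h\ge1$. If $x\in T^j(X)\setminus T^{j+1}(X)$, then
\[-h(x)=L^{j+1}h(x)-h(x)\ge\sum_{i=0}^jL^i1(x)\ge j+1.\]
So for $j\ge\|h\|_\infty$, the clopen set $Y=T^j(X)$ satisfies $T(Y)=Y$. The groupoid of $T|_Y$ is the restriction of $G_T$ to $Y$, and is therefore minimal.

Suppose that $T|_Y$ is injective, and let $\nu$ be an invariant probability measure for this homeomorphism. Since $L^jh$ vanishes outside $Y$, we get $0=\nu(L^j(Lh-h))\ge\nu(L^j1)\ge1$, which is absurd. Hence Theorem~\ref{thm-noninjective} applies to $T|_Y$. Choose $n$ with $1\precsim n1_Y$. Given a nonempty open $U\subset X$, choose a nonempty open $V\subset Y$ with $n1_V\precsim1_U$. Then $1\precsim n1_Y\precsim n1_V\precsim1_U$.
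\end{proof}

The counterexample attaches a double cover to a subshift of the type constructed by Lindenstrauss--Weiss \cite{LW}. The characteristic class obstruction is modelled on those of Villadsen \cite{Vil} and Giol--Kerr \cite{GK}.

\begin{theorem}\label{thm-example}
There is a minimal local homeomorphism $T$ of a compact metrizable space $X$, with $G_T$ principal, and a clopen set $Y\subset X$ such that $\mu(Y)=1/3$ for all $\mu\in M(G_T)$, but $Y\not\prec X\setminus Y$.
\end{theorem}
\begin{proof}
Let $K=\R P^2$. We define sets $Q_n\subset K^{\ell_n}$ which are products of singletons and copies of $K$, such that the set $I_n\subset\{0,\dots,\ell_n-1\}$ of positions of the latter satisfies $|I_n|>\frac34\ell_n$. Start with $Q_0=K$. Given $Q_n$, let $w_n$ be the concatenation of the elements of a finite subset of $Q_n\times Q_n$ which is $2^{-n}$-dense in the maximum metric. Put $Q_{n+1}=Q_n^r\times\{w_n\}$, with $r\ge1$ large enough to retain the density condition.

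Let $S$ be the shift on $K^\Z$, and let $Y=\bigcap_n\bigcup_{k\in\Z}S^k(Q_n^\Z)$, a closed invariant set. Every point of $Y$ contains $w_n$, and $w_n$ contains a $2^{-n}$-approximation of every segment of length at most $\ell_n$ of every point of $Y$. So $S$ is minimal on $Y$. Fix $y^0\in\bigcap_nQ_n^\Z$. Since $Q_{n'}$ begins with $Q_n$ for $n'\ge n$, arbitrary changes of $y^0$ in the positions $I_n$ produce points of $Y$. In particular, $Y$ is infinite and $S$ acts freely on it.

Put $\widetilde Y=\{(y,v)\in Y\times\mathbb S^2\mid[v]=y_0\}$ and $X=Y\sqcup\widetilde Y$. Let $\pi\colon X\to Y$ be the identity on $Y$ and the double covering on $\widetilde Y$, and define $T=S\circ\pi\colon X\to Y\subset X$. Then
\[G_T=\{(x,k,x')\mid\pi(x)=S^k\pi(x')\}\]
is minimal and principal. Every invariant measure satisfies $\mu(\widetilde Y)=2\mu(Y)$.

Suppose that $Y\prec\widetilde Y$. Split the witnessing bisections according to the value of $k$, and pass to a finite subcover. We obtain disjoint open sets $O_1,\dots,O_N\subset\widetilde Y$ on which $\pi$ is injective, and integers $k_j$, with $Y=\bigcup_jS^{k_j}\pi(O_j)$. By shrinking, there are continuous $f_j\ge0$, supported in $O_j$, such that the sets $S^{k_j}\pi(\{f_j>0\})$ still cover $Y$. Define $\phi,\psi\colon\widetilde Y\to\R^2$ by
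\[\phi=\sum_jf_j\cdot(1,j),\qquad\psi(y,v)=\phi(y,v)-\phi(y,-v).\]
The vectors $(1,j)$ are pairwise non-proportional, and no $O_j$ contains a whole fiber of $\widetilde Y\to Y$. Therefore $\psi(y,v)=0$ forces every $f_j$ to vanish at both points $(y,\pm v)$.

For $v\in(\mathbb S^2)^{I_n}$, let $y(v)\in Y$ be obtained from $y^0$ by placing $[v_i]$ in each position $i\in I_n$. The map $v\mapsto\psi(S^iy(v),v_i)$ is odd in $v_i$ and even in the other variables. Together, these maps form a section of $\bigoplus_{i\in I_n}(\lambda_i\oplus\lambda_i)$ over $K^{I_n}$, where $\lambda_i$ is the tautological line bundle of the $i$-th factor. The top Stiefel--Whitney class of this bundle is the product of the squares of the classes of the $\lambda_i$, which is nonzero. So the section has a zero, and there is $y\in Y$ such that all $f_j$ vanish over $S^iy$ for all $i\in I_n$.

Let $R=\max|k_j|$. For each integer $l$ with $R\le l<\ell_n-R$, choose $j$ and a point $z\in\{f_j>0\}$ over $S^{l-k_j}y$. Then $0\le l-k_j<\ell_n$ and $l-k_j\notin I_n$. The pair $(l-k_j,z)$ determines $j$, and hence $l$. It follows that $\ell_n-2R\le2(\ell_n-|I_n|)<\ell_n/2$, which fails for large $n$.
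\end{proof}

\section{Comparison from boundary bounds}\label{sec-orient}
It remains to prove Theorem~\ref{thm-bound}. A subequivalence with target $2\cdot1_E$ can be read as a graph, in which a point of $E$ is an edge joining the points sent to it. To halve the target, one gives each edge to one of its ends so that every vertex receives an edge. This is the sinkless orientation problem of distributed computing \cite{GS}.

For ample groupoids and $e=0$, part (i) below is the three-to-two theorem of \cite[Theorem~B]{GL} and \cite[Theorem~B]{LMW}. Using it to absorb a highly divisible remainder is also the strategy of \cite{GL}, and the threshold argument in Step 4 goes back to \cite{GGKN}. The additional idea is Step 1, which produces a graph with clopen data on an arbitrary space.

\begin{prop}\label{prop-orient}
Let $G$ be amenable and second countable, and let $e$ be a boundary bound. Let $A\subset X$ be closed and $E\subset X$ open.
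\begin{enumerate}
\item If $3\cdot1_A\prec2\cdot1_E$, then $1_A\prec1_E+2e$.
\item If $2\cdot1_A\prec2\cdot1_E$ and $\ell\ge1$, then there is a closed set $Z$ such that $\ell1_Z\prec1$ and $1_A\prec1_E+2e+1_O$ for every open $O\supset Z$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $c=3$ in case (i) and $c=2$ in case (ii). Shrinking and Lemma~\ref{lem-refine} give open bisections $B_j$, indexed by a finite set $J_0\sqcup J_1$, with $c1_A\le\sum1_{r(B_j)}$, such that for each $i\in\{0,1\}$ the sets $s(B_j)$, $j\in J_i$, are disjoint subsets of $E$. Write $\phi_j=\theta_{B_j}$. By shrinking and the definition of $e$, there are open $R_j$ with
\[\overline{R_j}\subset s(B_j),\qquad c1_A\le\sum_j1_{\phi_j(R_j)},\qquad\sum_j1_{\partial R_j}\prec e.\]
Choose an open $N\supset\bigcup_j\partial R_j$ with $1_N\precsim e$. The open set $Q=\bigcup_j\phi_j(N\cap s(B_j))$ satisfies $1_Q\precsim2\cdot1_N\precsim2e$. Put $A_1=A\setminus Q$. Then
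\begin{equation}\label{eq-offboundary}
\phi_j(y)\in A_1\quad\Longrightarrow\quad y\notin\partial R_k\text{ for all }k.
\end{equation}

An \emph{orientation} is a pair of disjoint open sets $E_0,E_1\subset E$. It \emph{serves} the open set $\bigcup_i\bigcup_{j\in J_i}\phi_j(R_j\cap E_i)$, whose indicator function is $\precsim1_E$.

A \emph{letter} is a pair $t=(j,k)$ with one index in each of $J_0$ and $J_1$. Put $\bar t=(k,j)$ and $C_t=B_k(R_j\cap R_k)B_j^{-1}$, so that $C_{\bar t}=C_t^{-1}$. For a word $w=t_n\cdots t_1$, put $C_w=C_{t_n}\cdots C_{t_1}$ and $\theta_w=\theta_{C_w}$. We call $t_1$ its first letter and the words $t_i\cdots t_1$, $1\le i\le n$, its \emph{initial parts}. The word is \emph{reduced} if $t_{i+1}\ne\bar t_i$ for all $i$.

In case (ii), call a set \emph{sparse} if it is a union of compact sets $Z_w\subset s(C_w)$, indexed by the words of length $\ell$, such that the sets $\theta_{w'}(Z_w)$ are pairwise disjoint as $w$ and its initial part $w'$ vary. In case (i), only the empty set is called sparse. Sparse sets have sparse neighbourhoods, their closed subsets are sparse, and in case (ii) they satisfy $\ell1_Z\prec1$.

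Call a closed subset of $A_1$ \emph{good} if it is covered by a sparse set and the set served by an orientation. It suffices to prove that $A_1$ is good. Suppose not. If the intersection of a chain of closed sets is good, then by compactness so is a member of the chain. By Zorn's lemma, there is a minimal closed set $A_0\subset A_1$ which is not good. It is nonempty.

\smallskip\noindent\emph{Step 1: The graph on $A_0$ is clopen.}
Let $j\in J_i$ and $y\in R_j$ with $\phi_j(y)\in A_0$. We claim that $y$ lies in the compact set
\[F=\bigcup_{k\in J_{1-i}}\overline{R_k}\cap\phi_k^{-1}(A_0).\]
Otherwise, choose an open $W\ni y$ with $\overline W\subset R_j\setminus F$. The set $A_0\setminus\phi_j(W)$ is good. In an orientation witnessing this, add $W$ to $E_i$ and remove $\overline W$ from $E_{1-i}$. The new orientation serves $\phi_j(W)$, as well as every point of $A_0$ that was served before. So $A_0$ is good, a contradiction.

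Put $D_t=A_0\cap s(C_t)$. By \eqref{eq-offboundary}, $D_{(j,k)}=A_0\cap\phi_j(\overline{R_j}\cap\overline{R_k})$, so each $D_t$ is clopen in $A_0$. By the claim and \eqref{eq-offboundary}, we have $\theta_t(D_t)=D_{\bar t}$, and every point of $A_0$ lies in $D_t$ for at least $c$ letters $t$.

\smallskip\noindent\emph{Step 2: Patching.}
Let $S$ be clopen in $A_0$, and let $K_t\subset D_t\cap S$ be closed sets with
\begin{equation}\label{eq-patch}
\theta_t(K_t)\subset S\setminus K_{\bar t}\qquad\text{for all }t.
\end{equation}
We claim that any orientation can be modified to serve $\bigcup_tK_t$, together with the points of $A_0\setminus S$ that it served before. Put
\[F_i=\bigcup_{j\in J_i,\ k\in J_{1-i}}\phi_j^{-1}(K_{(j,k)}),\qquad F=\bigcup_j\overline{R_j}\cap\phi_j^{-1}(A_0\setminus S).\]
A point of $E$ lies in at most one $\overline{R_j}$ with $j\in J_0$ and at most one with $j\in J_1$. So by \eqref{eq-patch}, the compact sets $F_0,F_1,F$ are pairwise disjoint. Choose open sets $W_i\supset F_i$ with disjoint closures in $E\setminus F$, and replace $E_i$ by $(E_i\setminus\overline{W_{1-i}})\cup W_i$. This proves the claim.

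\smallskip\noindent\emph{Step 3: There are no cycles.}
Let $\Omega$ be the space of connected components of $A_0$. It is compact, Hausdorff and zero-dimensional, and its clopen sets are those of $A_0$. Words act on $\Omega$ by homeomorphisms between clopen sets. We claim that the fixed point set in $\Omega$ of every nonempty reduced word is nowhere dense.

Otherwise, let $w=t_n\cdots t_1$ be a shortest nonempty reduced word fixing a nonempty clopen set $O\subset\Omega$ pointwise. Then $t_1\ne\bar t_n$, since we could otherwise delete both letters. Proper subwords have nowhere dense fixed point sets. After shrinking $O$, we may therefore assume that the sets $O_i=\theta_{t_i\cdots t_1}(O)$, $0\le i<n$, are disjoint. Put $S=\bigcup_iO_i$ and $K_t=\bigcup\{O_{i-1}\mid t_i=t\}$. These sets satisfy \eqref{eq-patch}, and $\bigcup_tK_t=S$. As $A_0\setminus S$ is good, Step 2 shows that $A_0$ is good. This contradiction proves the claim.

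\smallskip\noindent\emph{Step 4: Conclusion in case (i).}
For $x\in A_0\cap s(C_w)$, write $C_wx$ for the arrow of $C_w$ with source $x$. These arrows, including the units for the empty word, form an open subgroupoid $H$ of $G|_{A_0}$. Locally closed subgroupoids of amenable groupoids are amenable \cite[Proposition~5.1.1]{ADR}, so $H$ is amenable.

Since $X$ is clopen in $G$, the set of $x\in A_0$ for which $C_wx$ is a unit is clopen in $A_0$. By Step 3, it is empty if $w$ is nonempty and reduced. So $H_x=H\cap s^{-1}(x)$ is in bijection with the set of reduced words defined at $x$.

By amenability, there is $\xi\in C_c(H)_+$ with $\sum_{h\in H_x}\xi(h)=1$ for all $x\in A_0$ and
\[\sum_{h\in H_{r(g)}}|\xi(hg)-\xi(h)|<\tfrac13\qquad\text{whenever }g=C_tx,\ x\in D_t.\]
For $x\in D_t$, let $m_t(x)$ be the sum of $\xi(C_wx)$ over the reduced words $w$ with first letter $t$ that are defined at $x$. This is a continuous function on $D_t$. Right multiplication by $C_tx$ maps the reduced words at $\theta_t(x)$ which do not have first letter $\bar t$ bijectively onto the reduced words at $x$ with first letter $t$. Hence
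\[m_t(x)+m_{\bar t}(\theta_t(x))>\tfrac23.\]
So the closed sets $K_t=\{m_t\le\frac13\}$ satisfy \eqref{eq-patch} with $S=A_0$. They cover $A_0$, because at each point at least three of the $m_t$ are defined and their sum is at most $1$. By Step 2, $A_0$ is good, a contradiction.

\smallskip\noindent\emph{Step 5: Conclusion in case (ii).}
By Step 3, some point of $\Omega$ is not fixed by any nonempty reduced word of length at most $4\ell$. Let $\mathcal W$ be the set of reduced words of length at most $2\ell$ defined at this point, including the empty word. Choose a clopen neighbourhood $O$ on which exactly the same such words are defined, and for which the sets $\theta_w(O)$, $w\in\mathcal W$, are disjoint. Let $S$ be the union of these sets, and let $K_t$ be the union of those for which $w$ has last letter $\bar t$. Then \eqref{eq-patch} holds, and $\bigcup_tK_t=S\setminus O$.

The set $A_0\setminus S$ is good. By Step 2, $A_0\setminus O$ is therefore covered by a served set and a sparse set $Z=\bigcup_wZ_w$, which we may take inside $A_0\setminus S$. Since $c=2$, some $w_0\in\mathcal W$ has length $\ell$. Add $O$ to $Z_{w_0}$. The disjointness condition persists, since no word of length at most $2\ell$ maps a point of $O$ into $A_0\setminus S$. So $Z\cup O$ is sparse and $A_0$ is good, which is the final contradiction.
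\end{proof}

We can now divide by arbitrary powers of two. Each division also halves the errors made earlier, which keeps the total error bounded.

\begin{proof}[Proof of Theorem~\ref{thm-bound}]
Let $f'$ be usc and $g'$ lsc, both bounded by $n$. The groupoid $G_n$ is amenable, and by Lemma~\ref{lem-basic}(iii) the function $e$, placed on one sheet, is a boundary bound for it. Apply Proposition~\ref{prop-orient} in $G_n$ to
\[A=\{(x,i)\mid i\le f'(x)\},\qquad E=\{(x,i)\mid i\le g'(x)\}.\]
Part (i) shows that $3f'\prec2g'$ implies $f'\prec g'+2e$. In particular, for usc $z$, the relation $3^kz\prec(2^k+4)e$ implies $3^{k-1}z\prec(2^{k-1}+4)e$. By induction,
\begin{equation}\label{eq-absorb}
3^kz\prec2^ke\quad\Longrightarrow\quad z\prec5e.
\end{equation}

Suppose now that $2f'\prec2g'$. Choose $k$ with $n\precsim2^ke$, and apply part (ii) with $\ell=3^k$. The function $z=\sigma1_Z$ satisfies $3^kz\prec n$, and fattening gives $f'\prec g'+2e+h$ for every lsc $h\ge z$. By \eqref{eq-absorb}, we may take $h\precsim5e$. Thus $2f'\prec2g'$ implies $f'\prec g'+7e$. Consequently,
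\[2^kf\prec2^kg+14e\quad\Longrightarrow\quad2^{k-1}f\prec2^{k-1}g+14e,\]
and it suffices to find $k$ with $2^kf\prec2^kg$.

This is a standard argument of Tarski type. By regularity and compactness of $M(G)$, there are continuous $u\ge f$ and $0\le v\le g$ with $\mu(u)<\mu(v)$ for all $\mu\in M(G)$. A probability measure is invariant exactly when it annihilates all functions $\beta\circ\theta_B^{-1}-\beta$, where $B$ is an open bisection and $\beta\in C_c(s(B))_+$. These functions generate a cone which is a linear subspace, since $B$ may be replaced by $B^{-1}$. The Hahn--Banach theorem therefore gives finitely many $B_i$ and $\beta_i$ with
\[u+\sum_i\beta_i<v+\sum_i\beta_i\circ\theta_{B_i}^{-1}\qquad\text{on }X.\]
For a large integer $m$, the lsc functions $a=\lceil mu\rceil+1$ and $b=\sum_i\lceil m\beta_i\rceil$ satisfy
\[a+b\le mg+\sum_i\lceil m\beta_i\rceil\circ\theta_{B_i}^{-1}\precsim mg+b.\]
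Iterating gives $ja+b\precsim jmg+b$ for all $j$. By minimality, $b\precsim Cg$ for some integer $C$, so $ja\precsim(jm+C)g$. Let $j$ be the largest integer with $jm+C\le2^k$. For large $k$,
\[2^kf\le jmf+(m+C)\|f\|_\infty\le ja\precsim2^kg,\]
as required.
\end{proof}

\end{document}
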